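\documentclass[10pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Sh}{\mathrm{Sh}}
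\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sym}{\mathrm{Sym}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}

\begin{document}

\title{Completed cohomology of Shimura varieties in small dimensions,
and a question of Hill}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
For a simply connected group of Hermitian type, we show that Emerton's
rational completed cohomology at a prime $\gp$ is a finite dimensional
trivial representation in all dimensions below an explicit bound.
The bound is at least the real rank if $\gp$ is the only prime above $p$,
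or if the group is non-compact at only one real place.
In these cases the weak Emerton criterion holds in the dimension equal to
the real rank. Hill asked whether this is true for every simple group;
we show that it is false for $\SL_4$ over $\Q(\sqrt{-2})$.
The positive results rest on a bound for the annihilator of completed
cohomology in the enveloping algebra, and on a rigidity theorem for
admissible Banach space representations.
\end{abstract}

The following notation is in force in all sections.
\begin{itemize}
\item $k$ is a number field, $k_\infty=k\otimes\R$, and $\A$, $\A_f$ are its
rings of ad\`eles and finite ad\`eles.
\item $\gp$ is a prime of $k$ above the rational prime $p$, and
$k_p=k\otimes\Q_p$. A superscript $\gp$ (resp.\ $p$) means that $\gp$
(resp.\ every prime above $p$) is omitted.
\item $C$ is a completed algebraic closure of $\Q_p$, and $v$ is its
valuation, with $v(p)=1$.
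\item ``Locally analytic'' means locally $\Q_p$-analytic, and $\Pi_\la$ is the
space of locally analytic vectors of $\Pi$.
\end{itemize}

\section{Introduction and Statements of Results}

\subsection{Completed cohomology}

Let $\G/k$ be connected, absolutely simple and simply connected.
We assume that neither $\G(k_\infty)$ nor $\G(k_\gp)$ is compact, and we write
$m$ for the real rank of $\G(k_\infty)$. Choose a maximal compact subgroup
$K_\infty\subset\G(k_\infty)$. For a compact open subgroup
$K_f\subset\G(\A_f)$ put
$$
Y(K_f)=\G(k)\backslash\G(\A)/K_\infty K_f .
$$
Let $W$ be an irreducible algebraic representation of $\G$ over a finite
extension of $k_\gp$ which splits $\G$. It defines a local system on each
$Y(K_f)$, and the direct limit over $K_f$ of the cohomology of these local
systems will be written $H^\bullet_\cl(\G,W)$.

In order to interpolate these spaces, Emerton \cite{emerton} attached to
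each compact open subgroup $K^\gp\subset\G(\A_f^\gp)$ the spaces
$$
\tilde H^n(K^\gp)=\Big(\varprojlim_s\varinjlim_{K_\gp}
H^n(Y(K_\gp K^\gp),\Z/p^s)\Big)\otimes_{\Z_p}\Q_p .
$$
These are admissible unitary Banach space representations of $\G(k_\gp)$.
The pull-back maps for varying $K^\gp$ are injective, and we write
$\tilde H^n(\G)$ for the union. One can also complete at all the primes above
$p$ at once. This gives admissible representations $\tilde H^n(K^p)$ of
$\G(k_p)$.

\subsection{The weak Emerton criterion}

The two kinds of cohomology are linked by a $\G(\A_f)$-equivariant spectral
sequence (\S\S2.1--2.2 of \cite{emerton}):
\begin{equation}\label{ss}
E_2^{a,b}=\varinjlim_{K_\gp,\,K^\gp}
H^a_\cts\big(K_\gp,\tilde H^b(K^\gp)\otimes W\big)
\implies H^{a+b}_\cl(\G,W).
\end{equation}
The term $E_2^{0,n}$ records the locally algebraic vectors of
$\tilde H^n(\G)$ of the type dual to $W$. Emerton's construction of an
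eigenvariety in dimension $n$ requires the edge maps
\begin{equation}\label{edge}
H^n_\cl(\G,W)\longrightarrow E_2^{0,n}
\end{equation}
to be bijective. Hill \cite{hill} observed that this usually fails for $n=2$,
and found a substitute.

\begin{definition}[Hill]
The \emph{weak Emerton criterion} holds in dimension $n$ if (\ref{edge}) is
bijective for every non-trivial $W$, and if for trivial $W$ it is injective,
with cokernel a finite dimensional trivial representation of $\G(\A_f)$.
\end{definition}

Hill verified the criterion for $n=1$, and for $n=2$ when the congruence
kernel of $\G$ is finite. He then asked whether it always holds for $n=m$.
To answer this one has to understand the rows $b<m$ of (\ref{ss}).

\subsection{Our Main Results}

We say that $\G$ is \emph{of Hermitian type} if $\G(k_\infty)/K_\infty$ is a
Hermitian symmetric domain. In that case $k$ is totally real, and we write $d$
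for the complex dimension of the domain. A real place $\nu$ with $\G(k_\nu)$
non-compact singles out a simple root, occurring with coefficient $1$ in the
highest root. Let $c_\nu$ be the distance from this node to the affine node
in the extended Dynkin diagram. If $\G(k_\nu)$ is compact, let $c_\nu=0$.
The values are listed below, together with the least codimension $\beta_\nu$
of a proper boundary component of the domain of $\G(k_\nu)$.
$$
\begin{array}{l|ccc}
\G(k_\nu)&\text{real rank}&c_\nu&\beta_\nu\\ \hline
\SU(a,b),\ a\ge b\ge1&b&b&a+b-1\\
\Sp_{2g}(\R)&g&g&g\\
\Spin(2,l),\ l\ge3&2&2&l-1\\
\Spin^*(2l),\ l\ge4&\lfloor l/2\rfloor&l-2&2l-3\\
E_{6(-14)}&2&4&11\\
E_{7(-25)}&3&6&17
\end{array}
$$
An isomorphism of fields $\iota:\C\to C$ turns each real place $\nu$ into an
embedding $\iota\nu:k\to C$. We define
$$
c(\gp)=\max_\iota\sum_{\iota\nu\text{ induces }\gp}c_\nu .
$$

\begin{theorem}\label{finite}
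Let $\G$ be of Hermitian type and let $n<c(\gp)$. Then $\tilde H^n(\G)$ is
finite dimensional, and $\G(\A_f)$ acts trivially on it. Moreover $\G(k_\gp)$
acts trivially on $\tilde H^n(K^p)$ for every $K^p$.
\end{theorem}

\begin{theorem}\label{crit}
If $\G$ is of Hermitian type, then the weak Emerton criterion holds in every
dimension $n\le c(\gp)$.
\end{theorem}

There is no hypothesis here on the $k$-rank of $\G$ or on its congruence
kernel, and $p$ may be small or ramified. In each of the two cases below,
some $\iota$ sends all the non-compact places to $\gp$, so that
$c(\gp)=\sum_\nu c_\nu\ge m$.

\begin{corollary}
Let $\G$ be of Hermitian type, and assume either that
\begin{itemize}
\item[(a)] $\gp$ is the only prime of $k$ above $p$ (for example $k=\Q$), or
that
\item[(b)] $\G(k_\nu)$ is non-compact for only one real place $\nu$.
\end{itemize}
Then $\tilde H^n(\G)$ is a finite dimensional trivial representation for all
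$n<m$, and the weak Emerton criterion holds in dimension $m$.
\end{corollary}

For instance, the rational completed cohomology of a connected Hilbert modular
variety at an inert prime is finite dimensional in every dimension below the
middle one. When $\G$ is quasi-split at $\gp$, Theorem \ref{crit} also makes
Hill's construction of eigenvarieties (Theorem 3 of \cite{hill}) available in
all dimensions $n\le c(\gp)$.

Without the Hermitian hypothesis, the answer to Hill's question is negative.

\begin{theorem}\label{counter}
Let $k=\Q(\sqrt{-2})$, let $\gp$ divide $3$ and let $\G=\SL_4/k$, so that
$m=3$. Then the weak Emerton criterion fails in dimension $3$.
\end{theorem}

Theorem \ref{finite} is a consequence of two auxiliary results. For the first,
let $\G$ be of Hermitian type and fix $\iota$. Put
$$
\fg=\Lie(\G)\otimes_\Q C=\bigoplus_{\tau:k\to C}\fg_\tau ,
$$
and write $c_\tau=c_\nu$ when $\tau=\iota\nu$. Let $F=\prod_\tau F_\tau$ be the
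flag variety over $C$ which is the target of the Hodge--Tate period map.
It has dimension $d$. The factor $F_\tau$ is a point if $c_\tau=0$; otherwise
it is a variety of maximal parabolic subgroups, attached to the node above or
to its image under the opposition involution. For $\xi\in\fg$, let $F^\xi$ be
the zero locus of the vector field $\xi$ on $F$. We identify $\fg$ with its dual
by the Killing form, so that the associated variety of an ideal
$J\subset U(\fg)$, i.e.\ the zero set of $\gr J$, is a subset of $\fg$.

\begin{theorem}\label{ann}
Let $J_n$ be the annihilator of $\tilde H^n(K^p)_\la\otimes C$ in $U(\fg)$.
\begin{itemize}
\item[(a)] Every $\xi$ in the associated variety of $J_n$ satisfies
$\dim F^\xi\ge d-n$.
\item[(b)] If $\Sigma$ is a set of embeddings with
$n<\sum_{\tau\in\Sigma}c_\tau$, then there are two-sided ideals
$I_\tau\subset U(\fg_\tau)$ of finite codimension such that
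$\prod_{\tau\in\Sigma}I_\tau\subset J_n$.
\end{itemize}
\end{theorem}

Part (b) gives a filtration of the locally analytic vectors, on each step of
which \emph{some} $\fg_\tau$ acts locally finitely. There are many large
locally analytic representations with this property. Our second auxiliary
result, which is purely local, says that none of them is the full space of
locally analytic vectors in an admissible Banach space representation.

\begin{theorem}\label{rigid}
Let $\fh$ be a semi-simple Lie algebra over a finite extension $L/\Q_p$, and
write $\fh\otimes_{\Q_p}C=\bigoplus_{\tau:L\to C}\fh_\tau$. Let $K_1$ and $K_2$ be
compact $p$-adic Lie groups with $\Lie(K_1)=\fh$, and let $\Pi$ be an
admissible representation of $K_1\times K_2$ on a $\Q_p$-Banach space.
Suppose that $\Pi_\la\otimes C$ is killed by $\prod_\tau I_\tau$, where each
$I_\tau\subset U(\fh_\tau)$ is a two-sided ideal of finite codimension.
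Then $\Pi$ is admissible as a representation of $K_2$. In particular, if $K_2$
is trivial then $\Pi$ is finite dimensional.
\end{theorem}

Theorem \ref{finite} is deduced from these two results in \S\ref{sfinite}.
Theorems \ref{crit} and \ref{counter} are proved in \S\ref{scrit} and
\S\ref{scounter}. The proof of Theorem \ref{ann} occupies \S\ref{sann}, and
that of Theorem \ref{rigid} occupies \S\S\ref{sfilt}--\ref{srigid}.

\subsection{Some History}

Hill computed $\tilde H^0$, and expressed $\tilde H^1$ in terms of the
congruence kernel \cite{hill}. Theorem \ref{finite} may therefore be read as a
rational congruence subgroup property in higher dimensions. For $\SL_N$ with
$N$ large compared to $n$, finiteness of $\tilde H^n$ was proved, even
integrally, by Calegari and Emerton \cite{CEstab}. Calegari \cite{calegari}
related these stable groups to $p$-adic regulators, and the class used for
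Theorem \ref{counter} is such a regulator.

The completed cohomology of a Shimura variety vanishes above the middle
dimension \cite{scholze,RC,he}. Below the middle dimension, there are vanishing
theorems after localizing at generic ideals of the Hecke algebra, beginning
with \cite{CS}. The closest work to ours is that of Lan and Pan \cite{LP},
which builds on the geometric Sen theory of Pan \cite{pan22} and
Rodr\'\i guez Camargo \cite{RC}, and on a Kodaira vanishing theorem of Bhatt.
They show that for $n<d$ the locally analytic vectors are killed by a power of
an explicit ideal in the centre of $U(\fg)$. For Hilbert modular varieties,
Pan \cite{pan} obtained a filtration on each step of which at least $d-n$ of the
algebras $U(\fg_\tau)$ act through finite dimensional quotients. This contains
Theorem \ref{ann}(b) for those varieties, and both papers predict an extension
to other Shimura varieties. (A further vanishing result in the Hilbert case,
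which we do not use, is in \cite{JP}.) Our proof of Theorem \ref{ann} takes
all of its $p$-adic geometry from \cite{RC,LP}, and shifts dimensions as in
\cite{pan}. In place of calculations with infinitesimal characters it uses a
dimension count in the style of Borho and Brylinski \cite{BB}.

The passage from such a filtration to finite dimensionality, which is Theorem
\ref{rigid}, appears to be new. Its analogue for commutative groups is a
statement of Ax--Schanuel type \cite{ax}. The proof compares graded
distribution algebras with Iwasawa algebras modulo $p$, following
\cite{ST,AW}, and then varies the radius by a wall-crossing argument borrowed
from the theory of Gr\"obner fans \cite{MR}.

We prove nothing about $p$-torsion. Furthermore Theorem \ref{rigid} is false
with $\Q_p\times\Q_p$ in place of $L$, and so the following is left open.

\begin{question}
Do Theorems \ref{finite} and \ref{crit} hold with $\sum_\nu c_\nu$ in place of
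$c(\gp)$, however $p$ splits in $k$?
\end{question}

\section{Proof of Theorem \ref{finite}}\label{sfinite}

We assume Theorems \ref{ann} and \ref{rigid}. At a finite place, the group of
local points of $\G$ is either compact or generated by unipotent subgroups
(Theorem 7.6 of \cite{PR}). Hence $\G(k_\gp)$ has no proper subgroup of finite
index, and no non-trivial finite dimensional smooth representation. Also
$\G(\A_f)$ is generated by compact subgroups. Thus, in characteristic zero, a
smooth extension of trivial representations of $\G(\A_f)$ is trivial.

\begin{lemma}\label{IH}
Let $K_f$ be neat, and let $Y^*$ be the Baily--Borel compactification of
$Y=Y(K_f)$. For $b<c(\gp)$, the restriction map $I\!H^b(Y^*)\to H^b(Y)$ on
rational cohomology is bijective.
\end{lemma}

\begin{proof}
The map is bijective whenever $b$ is less than the codimension of
$Y^*\setminus Y$. A proper $k$-parabolic subgroup is proper at every real
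place, so this codimension is at least $\sum\beta_\nu$. The table shows that
$\sum\beta_\nu\ge\sum c_\nu\ge c(\gp)$.
\end{proof}

Throughout the following steps, $b<c(\gp)$.
\medskip

\emph{Step 1.} Let $K'$ be a compact open subgroup of the product of the local
groups at the primes above $p$ other than $\gp$. Choose $\iota$ attaining the
maximum in the definition of $c(\gp)$, and let $\Sigma$ be the set of
embeddings which induce $\gp$. By Theorem \ref{ann}(b), we may apply Theorem
\ref{rigid} to $\Pi=\tilde H^b(K^p)$, with $L=k_\gp$ and $K_2=K'$. Therefore
$\Pi$ is admissible over $K'$.

Let $\Pi^\circ$ be the unit ball. Then $\Pi^\circ/p^s$ is the union of its
invariants under the open subgroups of $K'$. These groups of invariants are
finite and $\G(k_\gp)$-stable. Hence $\G(k_\gp)$ acts trivially on each
$\Pi^\circ/p^s$, and so on $\Pi$.
\medskip

\emph{Step 2.} There is a Hochschild--Serre spectral sequence (see
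\cite{CEsurvey})
$$
H^a_\cts(K',\tilde H^b(K^p))\implies\tilde H^{a+b}(K'K^p).
$$
An admissible representation of $K'$ has finite dimensional cohomology, since
the Iwasawa algebra is Noetherian. The levels $K'K^p$ are cofinal, so every
$\tilde H^b(K^\gp)$ is finite dimensional. The group $\G(k_\gp)$ preserves a
lattice in this space, and therefore acts trivially. Let $\fg_\gp$ be the Lie
algebra of $\G(k_\gp)$ over $\Q_p$. By Lazard's comparison theorem
\cite{lazard}, the low rows of (\ref{ss}) are
\begin{equation}\label{rows}
E_2^{a,b}=H^a(\fg_\gp,W)\otimes\tilde H^b(\G),\qquad b<c(\gp).
\end{equation}

\emph{Step 3.} By Lemma \ref{IH}, Zucker's conjecture \cite{looijenga,SS} and
\cite{BC}, we have
$$
H^b_\cl(\G,\C)=\bigoplus_\pi H^b(\Lie\,\G(k_\infty),K_\infty;\pi_\infty)
\otimes\pi_f ,
$$
where $\pi$ runs over the discrete spectrum, with multiplicity. Taking
$K^\gp$-invariants in (\ref{ss}) and (\ref{rows}), we see that the
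$K^\gp$-invariants of the left hand side are finite dimensional. So for each
$\pi$ which contributes, $\pi_\gp$ is finite dimensional, and hence trivial.
By strong approximation $\G(k)\G(k_\gp)$ is dense in $\G(\A)$, and so $\pi$ is
the space of constant functions. Thus $H^b_\cl(\G,\Q_p)$ is a finite
dimensional trivial representation of $\G(\A_f)$.
\medskip

\emph{Step 4.} Take trivial coefficients. The space
$\tilde H^b(\G)=E_2^{0,b}$ has a finite filtration, whose steps are a quotient
of $H^b_\cl(\G,\Q_p)$ and subquotients of the $E_2^{a,b+1-a}$ with $a\ge2$.
By (\ref{rows}), Step 3 and induction on $b$, all these steps are finite
dimensional and trivial. The same therefore holds for $\tilde H^b(\G)$. \qed

\section{Proof of Theorem \ref{crit}}\label{scrit}

\subsection{A Shimura datum}\label{datum}

Let $G=\mathrm{Res}_{k/\Q}\G$. Its adjoint group carries a Shimura datum.
Choose a special point $h$, factoring through a maximal $\Q$-torus $T$ of the
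adjoint group; then $T(\R)$ is compact. Put $G_1=G\rtimes T$, and regard $h$
as a map into the second factor. This defines a Shimura datum for $G_1$. The
derived group of $G_1$ is $G$. Its centre is isomorphic to the preimage of $T$
in $G$, and so is anisotropic over $\R$.

Let $U^p$ be a neat tame level for $G_1$, and put $K^p=U^p\cap\G(\A_f^p)$. Let
$K_p=K_\gp\times K'$ be compact and open in $\G(k_p)$. Let $Z_p$ be a compact
open subgroup of the centre of $G_1(\Q_p)$ which meets $\G(k_p)$ trivially, and
put $U_p=K_p\times Z_p$. The levels $K_f=K^pK_p$ arising in this way are
cofinal.

The image of $G_1(\Q)\cap U^pU_p$ in $T(\Q)$ is finite and neat, hence trivial.
So $Y(K_f)$ is a connected component of the Shimura variety $\Sh_{U^pU_p}$,
and the part of the $U_p$-tower lying over this component is the product of
$Z_p$ with the $K_p$-tower of $Y(K_f)$. We draw two conclusions.
\begin{itemize}
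\item[(S1)] $\tilde H^n(K^p)$, with $Z_p$ acting trivially, is a closed
$U_p$-subrepresentation of the completed cohomology of $\Sh$ at tame level
$U^p$.
\item[(S2)] $Y(K_f)$ and its $K_\gp$-tower, with the action of $K_\gp$, are
defined over a number field. Indeed this tower is obtained from the canonical
model by dividing by $K'\times Z_p$ and restricting to one component of the
base.
\end{itemize}

\subsection{The edge map}

Let $n\le c(\gp)$. If $W$ is non-trivial then $H^\bullet(\fg_\gp,W)=0$, as
$\fg_\gp$ is semi-simple. By (\ref{rows}) the rows $b<n$ vanish, and
(\ref{edge}) is bijective.

Now take trivial coefficients. The cokernel of (\ref{edge}) is filtered by
subquotients of the $E_2^{a,n+1-a}$ with $a\ge2$. By (\ref{rows}) and Theorem
\ref{finite}, it is finite dimensional and trivial.

It remains to prove injectivity, and for this we use weights. Let $Y=Y(K_f)$
be as in \S\ref{datum}, and put $K^\gp=K'K^p$. It is enough to show that
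$$
\rho_n:H^n(Y,\Q_p)\to\tilde H^n(K^\gp)^{K_\gp}
$$
is injective. Using (S2), choose a geometric Frobenius element $\phi$ at a
prime of sufficiently large residue characteristic. Since $Y$ is smooth, the
eigenvalues of $\phi$ on $H^n(Y,\Q_p)$ are Weil numbers of weight $\ge n$
\cite{weil2}. For $b<n$, those on $H^b(Y,\Q_p)$ have weight exactly $b$, by
Lemma \ref{IH} and the purity of intersection cohomology \cite{BBD}.

For $b<n$, let $Q_b$ be the characteristic polynomial of $\phi$ on the finite
dimensional space $\tilde H^b(K^\gp)$. We claim that for $i\le n$,
\begin{equation}\label{kill}
\prod_{b<i}Q_b(\phi)\ \text{ kills the kernel and the cokernel of }\rho_i .
\end{equation}
To see this, let $H^b_s$ be the direct limit of the groups $H^b(-,\Z/p^s)$ over
the $K_\gp$-tower. The torsion in $\varprojlim H^b_s$, and the cokernels of the
projections $\varprojlim H^b_s\to H^b_s$, are killed by a fixed power of $p$
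(Theorem 1.1 of \cite{CEsurvey}). So $p^NQ_b(\phi)$ kills $H^b_s$, for some $N$
independent of $s$. The \'etale Hochschild--Serre spectral sequence
$H^a(K_\gp,H^b_s)\Rightarrow H^{a+b}(Y,\Z/p^s)$ commutes with $\phi$. Hence
$\prod_{b<i}p^NQ_b(\phi)$ kills the kernel and cokernel of
$H^i(Y,\Z/p^s)\to(H^i_s)^{K_\gp}$. The groups $H^i(Y,\Z/p^s)$ are finite, so we
may pass to the limit over $s$, and (\ref{kill}) follows.

For $b<n$, the target of $\rho_b$ is all of $\tilde H^b(K^\gp)$. By
(\ref{kill}) and induction, the roots of $Q_b$ have weight $\le b$. Applying
(\ref{kill}) once more, the eigenvalues of $\phi$ on $\ker\rho_n$ have weight
$<n$. They also have weight $\ge n$, so $\ker\rho_n=0$. \qed

\section{Proof of Theorem \ref{counter}}\label{scounter}

Let $D$ be the quaternion algebra over $k=\Q(\sqrt{-2})$ ramified at the two
primes above $3$, and let $\G_0=\SL_1(D)$. Note that $k_\gp=\Q_3$. The
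$\gp$-power congruence tower of $\G_0$ is the tower of closed hyperbolic
$3$-manifolds studied by Calegari and Dunfield \cite{CD}. Boston and Ellenberg
\cite{BE} proved that these manifolds are rational homology spheres by
establishing the following fact: \emph{for a sufficiently deep group $\Gamma_0$
in the tower, the pro-$3$ completion of $\Gamma_0$ maps isomorphically onto an
open subgroup $K_0$ of $\G_0(k_\gp)$.}

Let $\Lambda=\Z_3[[K_0]]$, and let $\tilde H_\bullet$ be the completed homology
of the tower. By the fact just quoted, $\tilde H_1$ is the inverse limit of the
abelianizations of the open normal subgroups of $K_0$, which is zero. By
Poincar\'e duality $\tilde H_2=H^1(\Gamma_0,\Lambda)$, and there is an exact
sequence
$$
\Ext^1_\Lambda(\Z_3,\Lambda)\to H^1(\Gamma_0,\Lambda)\to
\Hom_\Lambda(\tilde H_1,\Lambda).
$$
The first term vanishes because $\dim K_0=3$. Hence $\tilde H_2=0$. The
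Hochschild--Serre spectral sequence now shows that
$H^3_\cts(K_0,\Q_3)\to H^3(\Gamma_0,\Q_3)$ is injective.

Left multiplication on $D$ embeds $\G_0$ in $\G=\SL_4$. The cocycle
$\mathrm{tr}([X,Y]Z)$ defines a class in $H^3(\fg_\gp,\Q_3)$ whose restriction to
the Lie algebra of $K_0$ is non-zero. By Lazard's theorem it gives a class
$y\in H^3_\cts(K_\gp,\Q_3)$. Let $\Gamma=\G(k)\cap K_\gp K^\gp$. Since
$\Gamma\cap\Gamma_0$ has finite index in $\Gamma_0$, the pull-back of $y$ to
$\Gamma\cap\Gamma_0$ is non-zero. So is its pull-back to $\Gamma$.

We have shown that $E_2^{3,0}\to H^3_\cl(\G,\Q_3)$ is non-zero. Its image lies
in the kernel of (\ref{edge}). \qed

\section{Proof of Theorem \ref{ann}}\label{sann}

\subsection{Geometric input}

For $x\in F$, let $\fn_x$ be the nilradical of the stabilizer of $x$ in $\fg$.
These spaces form a sub-bundle $\fn^0$ of $\fg^0=\cO_F\otimes\fg$. Let $\omega$
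be the canonical bundle of $F$; its inverse is ample. We shall apply the
following to the Shimura datum of \S\ref{datum}.

\begin{theorem}[Rodr\'\i guez Camargo, Lan--Pan]\label{input}
Let $S$ be the topological space underlying the toroidally compactified
Shimura variety over $C$, of tame level $U^p$ and infinite level at $p$. Let
$\cO^\la$ be the sheaf of locally analytic sections of its completed structure
sheaf. The Lie algebra $\fg$ acts on $\cO^\la$ by derivations, and the
Hodge--Tate period map gives a $\fg$-equivariant morphism of ringed spaces
$\pi:(S,\cO^\la)\to(F,\cO_F)$. Moreover:
\begin{itemize}
\item[(i)] $\fn^0$ acts on $\cO^\la$ by zero;
\item[(ii)] $H^n(S,\cO^\la)$ is isomorphic, as a $\fg$-module, to the space of
locally analytic vectors in the $n$-th completed cohomology with coefficients
in $C$;
\item[(iii)] $H^n(S,\pi^*\omega^j)=0$ for all $n<d$ and $j\ge1$.
\end{itemize}
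\end{theorem}

Parts (i) and (ii) are among the main results of \cite{RC} (see \S1.1 and
Theorem 6.2.6 there). Part (iii) is a case of Theorem 4.3.4 of \cite{LP},
which gives this vanishing for the inverse of any automorphic line bundle
having a positive power that extends to an ample bundle on the Baily--Borel
compactification. By the Kodaira--Spencer isomorphism (\S1.1 of \cite{RC}),
the automorphic bundle corresponding to $\omega^{-1}$ is the canonical bundle
of the Shimura variety, which has this property.

\subsection{Two lemmas on flag varieties}

\begin{lemma}\label{codim}
For non-zero $\xi\in\fg_\tau$, we have $\dim F_\tau^\xi\le\dim F_\tau-c_\tau$.
\end{lemma}

\begin{proof}
We may assume that $c_\tau>0$. Let $P$ be a standard parabolic subgroup of the
type parametrized by $F_\tau$, let $\alpha$ be the simple root which it omits,
and let $\lambda$ be the corresponding fundamental coweight. The opposition
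involution fixes the affine node, so $\alpha$ is at distance $c_\tau$ from that
node. Let $\theta$ be the highest root and $B^-$ the opposite Borel subgroup.

The locus in $\mathbb P(\fg_\tau)$ where $\dim F_\tau^\xi$ is maximal is closed
and invariant, so it contains a $B^-$-fixed point. We may therefore assume that
$\xi$ is a root vector for $-\theta$. Then $F_\tau^\xi$ is a union of cells
$B^-wP/P$, where $w$ is minimal in its coset. Such a cell has codimension
$\ell(w)$, and it occurs exactly when $\langle\theta,w\lambda\rangle\le0$.

By induction on $\ell(w)$, the difference $\lambda-w\lambda$ is a combination of
simple coroots at distance at most $\ell(w)-1$ from $\alpha$. If the cell
occurs, then $\langle\theta,\lambda-w\lambda\rangle\ne0$, since
$\langle\theta,\lambda\rangle=1$. So one of these coroots is adjacent to the
affine node, and $c_\tau\le\ell(w)$.
\end{proof}

Let $\cD$ be the enveloping algebra of the Lie algebroid $\fg^0/\fn^0$, i.e.\
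the quotient of the smash product $\cO_F\otimes U(\fg)$ by the ideal generated
by $\fn^0$. For a vector bundle $\cE$ on $F$, right multiplication makes
$H^s(F,\cE\otimes_{\cO_F}\cD)$ into a right $U(\fg)$-module. We define
$\cD_\tau$ on $F_\tau$ in the same way, so that $\cD=\boxtimes_\tau\cD_\tau$.

\begin{lemma}\label{support}
The module $H^s(F,\cE\otimes\cD)$ is finitely generated, and every $\xi$ in its
associated variety satisfies $\dim F^\xi\ge s$. For a vector bundle $\cE_\tau$
on $F_\tau$, the space $H^s(F_\tau,\cE_\tau\otimes\cD_\tau)$ is finite
dimensional if $s>\dim F_\tau-c_\tau$.
\end{lemma}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $\gr\cD=\Sym(\fg^0/\fn^0)$. The
orthogonal complement of $\fn_x$ is the stabilizer of $x$, so $\gr\cD$ is the
sheaf of functions on
$$
\tilde\fg=\{(x,\xi)\in F\times\fg: x\in F^\xi\}.
$$
The projection $\tilde\fg\to\fg$ is proper, with fibres $F^\xi$. Hence
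$H^s(F,\cE\otimes\gr\cD)$ is a finitely generated $\Sym(\fg)$-module, supported
where the fibre has dimension at least $s$.

Filter $H^s(F,\cE\otimes\cD)$ by the images of the spaces
$V_i=H^s(F,\cE\otimes\cD_{\le i})$. This filtration is exhaustive. The
$\Sym(\fg)$-module $\bigoplus_i\mathrm{coker}(V_{i-1}\to V_i)$ surjects onto the
associated graded module, and injects into $H^s(F,\cE\otimes\gr\cD)$. This
proves the first assertion. The same argument on $F_\tau$, combined with Lemma
\ref{codim}, gives a finitely generated module whose associated variety lies
in $\{0\}$. This proves the second.
\end{proof}

\subsection{The annihilator}

We may assume that $n<d$: otherwise (a) is empty, and so is (b), because
$c_\tau\le\dim F_\tau$. By (S1) and Theorem \ref{input}(ii), it is enough to
prove both statements for the annihilator $J$ of $H^n(S,\cO^\la)$.

Put $s=d-n$ and $\cE_0=\cO_F$. For $0\le i<s$, choose $j_i\ge1$ such that
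$\cE_i\otimes\omega^{-j_i}$ is globally generated, and define an equivariant
vector bundle $\cE_{i+1}$ by the exact sequence
$$
0\to\cE_{i+1}\to H^0(F,\cE_i\otimes\omega^{-j_i})\otimes\omega^{j_i}\to\cE_i\to0 .
$$
These sequences are locally split, so they remain exact after applying
$\pi^*$. By Theorem \ref{input}(iii), the connecting maps
$H^{n+i}(S,\pi^*\cE_i)\to H^{n+i+1}(S,\pi^*\cE_{i+1})$ are injective. Writing
$\cE=\cE_s$, we obtain an injection
\begin{equation}\label{inj}
H^n(S,\cO^\la)\hookrightarrow H^d(S,\pi^*\cE).
\end{equation}
Up to sign, it is the cup product with the class in $H^s(F,\cE)$ of the spliced
extension. Let $\eta$ be the image of that class in $V=H^s(F,\cE\otimes\cD)$.

By Theorem \ref{input}(i), $\cO^\la$ is a module over $\pi^{-1}\cD$. This gives
a pairing of sheaves $\pi^{-1}(\cE\otimes\cD)\times\cO^\la\to\pi^*\cE$, and hence
a cup product
$$
V\times H^n(S,\cO^\la)\to H^d(S,\pi^*\cE).
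$$
For $u\in U(\fg)$ we have $\eta u\cup x=\eta\cup ux$, since the corresponding
identity holds for the pairing of sheaves. If $\eta u=0$, then the injectivity
of (\ref{inj}) forces $ux=0$ for all $x$. Thus $J$ contains the annihilator of
$\eta$, and $U(\fg)/J$ is a subquotient of $V$. Part (a) follows from Lemma
\ref{support}.

For (b), filter $\cE$ by irreducible equivariant bundles. Each of these has
the form $\boxtimes_\tau\cE_\tau$. By the K\"unneth formula, $V$ has a finite
filtration by subquotients of modules
$$
\bigotimes_\tau H^{s_\tau}(F_\tau,\cE_\tau\otimes\cD_\tau),\qquad
s_\tau\le\dim F_\tau,\qquad\sum_\tau(\dim F_\tau-s_\tau)=n .
$$
Since $n<\sum_{\tau\in\Sigma}c_\tau$, in each such module there is a
$\tau\in\Sigma$ with $\dim F_\tau-s_\tau<c_\tau$. By Lemma \ref{support}, the
module is killed by an ideal of finite codimension in $U(\fg_\tau)$. A product
of such ideals in $U(\fg_\tau)$ again has finite codimension, and the different
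$U(\fg_\tau)$ commute. So a product $\prod_{\tau\in\Sigma}I_\tau$ kills $V$, and
is therefore contained in $J$. \qed

\section{Some Filtered Rings}\label{sfilt}

This section contains the algebra needed for Theorem \ref{rigid}. The result
which we shall use is Proposition \ref{constant}.

\subsection{Valuations on distributions}\label{val}

Let $X_1,\dots,X_n$ be a basis for the Lie algebra of a $p$-adic Lie group, and
let $w_1,\dots,w_n\ge2$ be any integers. Multiply the $X_i$ by a large power of
$p$. Their $\Z_p$-span $\cL$ then satisfies $[\cL,\cL]\subset p^N\cL$, with $N$
as large as we please. By the Campbell--Hausdorff formula, $K=\exp\cL$ is an
open subgroup, and
$$
\exp\Big(\sum a_iX_i\Big)\mapsto\min_i\,(v(a_i)+w_i)
$$
is a $p$-valuation on $K$. Its graded Lie algebra is abelian, and the elements
$\exp X_i$ form an ordered basis.

Let $\Lambda=\Z_p[[K]]$, $b_i=\exp(X_i)-1$,
$b^\alpha=b_1^{\alpha_1}\cdots b_n^{\alpha_n}$ and $|\alpha|=\sum w_i\alpha_i$.
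By Lazard's theory (\cite{lazard}, or \S28 of \cite{schneider}), $\Lambda$
consists of all series $\sum d_\alpha b^\alpha$ with $d_\alpha\in\Z_p$, and
$\min(v(d_\alpha)+|\alpha|)$ is a valuation on $\Lambda$ with commutative graded
ring. Thus $b^\alpha b^\beta=b^{\alpha+\beta}+\sum_\gamma d_\gamma b^\gamma$, where
$v(d_\gamma)+|\gamma|\ge|\alpha+\beta|+1$. As $v(d_\gamma)\ge0$, it follows that
\begin{equation}\label{structure}
v(d_\gamma)+t|\gamma|\ge t|\alpha+\beta|+t\qquad(0<t\le1).
\end{equation}

Let $E/\Q_p$ be a finite ramified extension, with integers $\cO$, uniformizer
$\varpi$ and residue field $\kappa$. Put $t_0=v(\varpi)$, and define
$$
\Lambda_E=\cO\otimes\Lambda,\qquad
A=\Big\{\sum d_\alpha b^\alpha:\varpi^{|\alpha|}d_\alpha\in\cO\Big\},\qquad
A_\Q=A[1/p].
$$
By (\ref{structure}), $A$ is a ring containing $\Lambda_E$. The distribution
algebra $D(K,E)$ consists of the series with $v(d_\alpha)+t|\alpha|\to\infty$
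for every $t>0$ (\S4 of \cite{ST}), and so it is a subring of $A_\Q$. In this
ring, $X_i=\log(1+b_i)$.

Let $R=\kappa[\epsilon^{\pm1},B_1,\dots,B_n]$, and let $t_0<t<1$ be a real number.
We give the monomial $\epsilon^jB^\alpha$ the \emph{weight} $|\alpha|$ and the
\emph{$t$-degree} $jt_0+t|\alpha|$. To a term $u\varpi^jb^\alpha$ with
$u\in\cO^\times$ we attach the element $\bar u\epsilon^jB^\alpha$ of $R$. For
non-zero $x\in A_\Q$, let $v_t(x)$ be the least $t$-degree among the terms of
$x$, and let the \emph{symbol} $\sigma_t(x)\in R$ be the sum of the elements
attached to the terms of that $t$-degree. By (\ref{structure}), $v_t$ is a
valuation on $A_\Q$ with graded ring $R$, and $\sigma_t$ is multiplicative.

The graded rings of $\Lambda_E$ and $A$ are the polynomial rings
$\kappa[\epsilon,B_i]$ and $\kappa[\epsilon,\epsilon^{-w_i}B_i]$. In either of
these, only finitely many monomials have $t$-degree below a given bound. Hence
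$\Lambda_E$ and $A$ are compact for $v_t$ and Noetherian, and all submodules of
their finite free modules are closed. Polynomials in the $b_i$ are dense in
both rings.

We use the same notation in a free module with basis $\be_1,\dots,\be_r$, these
vectors having weight and degree $0$. For a submodule $N$, we write
$\sigma_t(N)$ for its graded module, which is spanned by the symbols of its
elements. For a monomial $\mu=\epsilon^jB^\alpha\be_i$, put
$\tilde\mu=\varpi^jb^\alpha\be_i$.

\subsection{Varying the valuation}

\begin{lemma}\label{standard}
Let $A'$ be $\Lambda_E$ or $A$, and let $N\subset(A')^r$ be a submodule. Let $\cB$
be a set of monomials which spans $(\gr A')^r/\sigma_t(N)$ over $\kappa$, but is
linearly dependent in this quotient. Then $N$ contains an element
$\sum_{\mu\in\cB}u_\mu\tilde\mu$, with the $u_\mu$ in $\cO^\times\cup\{0\}$ and not
all zero.
\end{lemma}

\begin{proof}
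Choose $\mu_0\in\cB$ so that $\cB'=\cB\setminus\{\mu_0\}$ still spans. Given a
non-zero $x\in(A')^r$, we can increase $v_t(x)$ by subtracting an element of $N$
and unit multiples of some $\tilde\mu$, where the $\mu$ are in $\cB'$ and have
$t$-degree $v_t(x)$. Start with $x=\tilde\mu_0$ and repeat. The valuations tend
to infinity, and no monomial is used twice. Since $N$ is closed, the lemma
follows.
\end{proof}

For non-zero $h$ in $R$ or $R^r$, let $h_+$ and $h_-$ be its homogeneous
components of lowest and of highest weight, respectively. For a submodule $H$,
let $H_\pm$ be the span of all the $h_\pm$ with $h\in H$. This is again a
submodule. If $H$ is graded by $t$-degree, then it is enough to use those $h$
which are homogeneous for that grading.

\begin{lemma}\label{wall}
Let $N\subset A_\Q^r$ be a submodule, and let $t_0<t<1$. For all sufficiently
small $\delta>0$ we have $\sigma_{t\pm\delta}(N)=\sigma_t(N)_\pm$.
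\end{lemma}

\begin{proof}
It suffices to prove this for submodules of $A^r$: we may then apply it to
$N\cap A^r$ and invert $\epsilon$. Put $H=\sigma_t(N)$. For a fixed $x$, only
finitely many terms can contribute to the symbols near $t$. Hence
$\sigma_{t\pm\delta}(x)=\sigma_t(x)_\pm$ for small $\delta$. As $H_\pm$ is finitely
generated, we deduce that $H_\pm\subset\sigma_{t\pm\delta}(N)$ for small $\delta$.

Let $\cB$ be a basis of $(\gr A)^r/H_\pm$ consisting of monomials. If the
inclusion were strict, then Lemma \ref{standard} at $t\pm\delta$ would give a
non-zero $x=\sum_{\cB}u_\mu\tilde\mu$ in $N$. Then $\sigma_t(x)_\pm$ would be a
non-zero combination of elements of $\cB$ lying in $H_\pm$, which is impossible.
\end{proof}

\subsection{Modules coming from the Iwasawa algebra}\label{iwasawa}

Let $M=\Lambda^r/N^\circ$ be a module without $p$-torsion. The weight
filtration on $\F_p[[K]]$ has graded ring $\F_p[B]=\F_p[B_1,\dots,B_n]$, and
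$$
\gr(M/p)=\F_p[B]^r/\bar H ,
$$
where $\bar H$ is spanned by the lowest weight parts of the reductions modulo
$p$ of elements of $N^\circ$. Put $N=A_\Q N^\circ\subset A_\Q^r$ and
$\cG=R^r/R\bar H$.

\begin{lemma}\label{initial}
There is a number $t_1\in(0,1)$, independent of $E$, such that
$\sigma_t(N)=R\bar H$ whenever $t_0<t<t_1$.
\end{lemma}

\begin{proof}
Choose finitely many elements of $N^\circ$ which give rise to generators of
$\bar H$. Choose $t_1$ so that the weights of these generators are less than
$1/t_1$. A term whose coefficient is divisible by $p$ has $t$-degree at least
$1$. So for $t<t_1$, the symbols of our elements are the generators
themselves. Hence $\kappa[\epsilon]\bar H\subset\sigma_t(\cO\otimes N^\circ)$.

Suppose that this inclusion is strict. Let $\cB_0$ be a monomial basis of
$\gr(M/p)$, and apply Lemma \ref{standard} over $\Lambda_E$ to
$\cB=\{\epsilon^j\mu:j\ge0,\ \mu\in\cB_0\}$. We find a non-zero element
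$\sum_{\mu\in\cB_0}d_\mu\tilde\mu$ of $\cO\otimes N^\circ$. As $\cO\otimes M$ has no
$\varpi$-torsion, we may assume that some $d_\mu$ is a unit. The lowest weight
part of the reduction modulo $\varpi$ is then a non-zero combination of
elements of $\cB_0$ lying in $\kappa\otimes\bar H$. This is a contradiction.

It follows that $\sigma_t(E\otimes N^\circ)=R\bar H$. Finally,
$E\otimes N^\circ$ is $v_t$-dense in $N$, so the two modules have the same
symbols.
\end{proof}

The module $\cG$ is graded by weight. The minimal primes of its support are
therefore homogeneous for the weight.

\begin{proposition}\label{constant}
Let $\gP$ be a minimal prime of the support of $\cG$, and let $N'$ be a
submodule with $N\subset N'\subset A_\Q^r$. Then $\gP$ lies in the support of
$R^r/\sigma_t(N')$ either for all $t\in(t_0,t_1)$ or for none.
\end{proposition}

\begin{proof}
Put $H=\sigma_t(N')$, which contains $R\bar H$. By Lemma \ref{wall} and the
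connectedness of the interval, it is enough to show, for each sign, that
$(R^r/H)_\gP=0$ if and only if $(R^r/H_\pm)_\gP=0$. In this proof,
``homogeneous'' refers to the weight.

Suppose that $f\notin\gP$ kills $R^r/H$. Since $\gP$ is minimal, there are
$q\ge1$ and a homogeneous $g\notin\gP$ with $g\gP^q\cG=0$. Let $f'$ be the sum of
those homogeneous components of $f$ which are not in $\gP$. Then $f'-f\in\gP$,
so $g(f')^q$ kills $R^r/H$. Therefore $g(f'_\pm)^q$ kills $R^r/H_\pm$, and this
element is not in $\gP$.

Conversely, suppose that $(R^r/H_\pm)_\gP=0$. Then some homogeneous $g\notin\gP$
kills $R^r/H_\pm$. Choose $h_i\in H$ with $(h_i)_\pm=g\be_i$, and let $\Delta$ be
the determinant of $(h_1,\dots,h_r)$. Then $\Delta$ kills $R^r/H$, and
$\Delta_\pm=g^r\notin\gP$. As $\gP$ is homogeneous, $\Delta\notin\gP$.
\end{proof}

\section{Proof of Theorem \ref{rigid}}\label{srigid}

The idea is as follows. As $t$ decreases, the symbol of an element of
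$\fh_\tau$ runs through Frobenius twists of a collection of linear forms.
Proposition \ref{constant} allows us to keep the same $\tau$ while $t$ varies.
\medskip

\emph{Step 1: choice of coordinates.} Let $e$ and $f$ be the ramification index
and residue degree of $L$, and let $\lambda$ be a uniformizer of $L$. Let
$u_1,\dots,u_f$ be units lifting an $\F_p$-basis of the residue field. The
elements $\lambda^{-a}u_j$, for $0\le a<e$ and $1\le j\le f$, form a basis of
$L/\Q_p$. Let $x_{a,j}$ be the dual basis for the trace form. Choose an
$L$-basis $(Z_l)$ of $\fh$, and put $X_{l,a,j}=x_{a,j}Z_l$. The component of
$Z_l$ in $\fh_\tau$ is then
\begin{equation}\label{Ztau}
Z_{l,\tau}=\sum_{a,j}\tau(\lambda^{-a}u_j)\,X_{l,a,j}.
\end{equation}
We apply \S\ref{val} to the basis formed by the $X_{l,a,j}$, with weights
$$
w_{l,a,j}=2e+2(p-1)a ,
$$
together with a basis of $\Lie(K_2)$, with weights $2$. This involves rescaling
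the $Z_l$ and shrinking $K_1$ and $K_2$, which does not affect the theorem. So we
may assume that $K=K_1\times K_2$.

Each $I_\tau$ is the annihilator of a finite dimensional representation of the
semi-simple algebra $\fh_\tau$. It is therefore stable under conjugation by $K$,
and it is defined over a finite extension $E_0/\Q_p$, which we take to contain
every $\tau(L)$. We keep the notation $I_\tau$ for its forms over extensions of
$E_0$.

Write the dual of $\Pi$ as $M[1/p]$, with $M=\Lambda^r/N^\circ$ free of
$p$-torsion. By Theorem 7.1 of \cite{ST}, the dual of $\Pi_\la$ is
$D(K,\Q_p)\otimes_\Lambda M$. After replacing each $I_\tau$ by its image under
the antipode, we may assume that $\prod I_\tau$ kills
$D(K,E_0)\otimes_\Lambda M$. Choose non-constant monic polynomials
$\Phi_{l,\tau}$ over $E_0$ with $\Phi_{l,\tau}(Z_{l,\tau})\in I_\tau$.

For an integer $h\ge0$, put
$$
t(h)=\frac1{2e(p-1)p^h}.
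$$
Choose $h_0$ so large that $t(h_0)<t_1$, with $t_1$ as in Lemma \ref{initial},
and so that $-h_0+1$ is less than the valuation of every root of every
$\Phi_{l,\tau}$. Finally, choose $E\supset E_0$ so ramified that
$t_0<t(h_0+f)$. We now use the notation of \S\ref{iwasawa}.
\medskip

\emph{Step 2: choice of an embedding.} Let $\gP$ be a minimal prime of the
support of $\cG$. We claim that there is a single $\tau$ such that
\begin{equation}\label{one}
\sigma_t(z)\in\gP\qquad\text{for all non-zero }z\in I_\tau
\text{ and all }t\in(t_0,t_1).
\end{equation}
The left ideal $\cI_\tau=A_\Q I_\tau$ is stable under right multiplication by
$E[K]$. Its intersection with $A$ is closed, and $E[K]\cap A$ is dense in $A$,
so $\cI_\tau$ is two-sided. Number the embeddings $\tau_1,\dots,\tau_{ef}$, and
put
$$
N_i=N+\cI_{\tau_i}\cdots\cI_{\tau_1}A_\Q^r .
$$
Thus $N_0=A_\Q^r$ and $I_{\tau_i}N_{i-1}\subset N_i$. The product of all the
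$\cI_\tau$ is $A_\Q\prod I_\tau$, and $\prod I_\tau$ multiplies each basis vector
into $D(K,E)N^\circ\subset N$. Hence $N_{ef}=N$.

By Lemma \ref{initial}, there is a least $i$ with
$(R^r/\sigma_t(N_i))_\gP\ne0$. We have $i\ge1$, and by Proposition
\ref{constant}, $i$ does not depend on $t$. For $z\in I_{\tau_i}$, the symbol
$\sigma_t(z)$ multiplies $\sigma_t(N_{i-1})_\gP=R^r_\gP$ into the proper submodule
$\sigma_t(N_i)_\gP$. It is therefore not a unit of $R_\gP$. This proves
(\ref{one}) with $\tau=\tau_i$.
\medskip

\emph{Step 3: calculation of symbols.} Substitute
$X_{l,a,j}=\log(1+b_{l,a,j})$ in (\ref{Ztau}). Among the terms $\pm b^q/q$ with a
given value of $v(q)$, only the one in which $q$ is a power of $p$ can
contribute to a symbol. Consider the term with $q=p^s$ in the summand indexed
by $(a,j)$, and put $i=se+a$. Its weight and $t$-degree are
$$
w(i)=p^s\big(2e+2(p-1)a\big)\qquad\text{and}\qquad t\,w(i)-i/e .
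$$
The function $w$ is strictly increasing and convex: on the interval
$se\le i\le(s+1)e$ it is linear, with slope $2(p-1)p^s$. So for $t=t(h)$, the
$t$-degree is minimal exactly when $he\le i\le(h+1)e$, and
$$
v_{t(h)}(Z_{l,\tau})=-h+\tfrac1{p-1}.
$$
For $0\le a<e$, the component of $\sigma_{t(h)}(Z_{l,\tau})$ of weight $w(he+a)$
is thus a unit of $R$ times
\begin{equation}\label{form}
\sum_{j=1}^f\bar u_j\,B_{l,a,j}^{\,p^h}
=\Big(\sum_{j=1}^f\bar u_j^{\,p^{-h}}B_{l,a,j}\Big)^{p^h},
\end{equation}
where $\bar u_j\in\kappa$ is the reduction of $\tau(u_j)$.
\medskip

\emph{Step 4: conclusion.} Let $\tau$ be as in (\ref{one}), and let
$h_0\le h<h_0+f$. By the choice of $h_0$, the symbol of
$\Phi_{l,\tau}(Z_{l,\tau})$ at $t(h)$ is a power of the symbol of $Z_{l,\tau}$.
Hence $\sigma_{t(h)}(Z_{l,\tau})\in\gP$. Since $\gP$ is prime and homogeneous for
the weight, (\ref{form}) shows that
$$
\sum_{j=1}^f\bar u_j^{\,p^{-h}}B_{l,a,j}\in\gP\qquad(h_0\le h<h_0+f).
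$$
The $\bar u_j$ are linearly independent over $\F_p$, so the Moore matrix
$(\bar u_j^{\,p^{-h}})_{h,j}$ is invertible. Therefore every $B_{l,a,j}$ lies
in $\gP$.

This holds for every minimal prime $\gP$ of the support. So the $B_{l,a,j}$ act
nilpotently on $\cG$, and hence on $\gr(M/p)$. It follows that $\gr(M/p)$ is
finitely generated over the polynomial ring in the remaining variables, which
is $\gr\F_p[[K_2]]$. By completeness $M/p$ is finitely generated over
$\F_p[[K_2]]$, and by Nakayama's lemma $M$ is finitely generated over
$\Z_p[[K_2]]$. This means that $\Pi$ is admissible over $K_2$. \qed

\section{Some Examples}

\subsection{$\SL_2/k$ for $k$ totally real}

Here $d=m=[k:\Q]$ and $c(\gp)=[k_\gp:\Q_p]$. Suppose that $\gp$ is the only
prime above $p$. Then $\tilde H^n(\G)$ is a finite dimensional trivial
representation for $n<d$, and the weak Emerton criterion holds in the middle
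dimension. In particular the cuspidal cohomology embeds in $\tilde H^d(\G)$, so
the bound in Theorem \ref{finite} is sharp. Theorems \ref{finite} and
\ref{crit} likewise reach the middle dimension for $\SL_1(D)$, where $D$ is a
quaternion algebra over $k$, split at $\gp$ and at some real place.

\subsection{$\Sp_{2g}/\Q$}

Here $c(p)=m=g$ for every $p$. For $g=2$ we recover one of Hill's examples.
Let $g\ge3$. The exact sequence of low degree terms of (\ref{ss}) gives
$\tilde H^1(\G)=0$. As the edge map is injective in dimension $3$, we then have
an exact sequence
$$
0\to H^2_\cl(\G,\Q_p)\to\tilde H^2(\G)\to H^3(\mathfrak{sp}_{2g},\Q_p)\to0 .
$$
Both outer terms have dimension $1$, so $\tilde H^2(\G)=\Q_p^2$.

\subsection{Unitary groups}

Let $\G$ be $\SU(a,b)$ at one real place, with $a\ge b\ge1$, and compact at the
others. Then $c(\gp)=m=b$ for every $\gp$. This includes the anisotropic groups
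attached to division algebras with an involution of the second kind. For
$b\ge2$ we obtain the weak Emerton criterion in dimension $2$ without any
information about the congruence kernel.

When $b=1$, the variety $F$ is $\mathbb P^a$. Theorem \ref{ann}(a) says that for
$\xi$ in the associated variety of $J_n$, the component of $\xi$ at the
non-compact place differs from a scalar by a matrix of rank at most $n$.
Varying $\iota$, we see that this holds for every component of $\xi$.

\subsection{Exceptional groups}

For $\Q$-forms of $E_{6(-14)}$ and $E_{7(-25)}$ the real ranks are $2$ and $3$,
whereas $c(p)$ is $4$ and $6$. The weak Emerton criterion therefore holds for
these groups in all dimensions up to twice the real rank.

\end{document}
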